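# Cells that sense their own signal: A renormalized McKean–Vlasov limit for the parabolic-parabolic Keller–Segel model in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study $N$ Brownian cells of area $\varepsilon_N\to0$ which move in the plane, secrete a diffusing attractant and follow its gradient. Each cell interacts with the past of all the cells, itself included. Assuming that $N^{-1}\log(1/\varepsilon_N)\to\theta\in[0,\infty)$, we prove propagation of chaos for every sensitivity and every $\theta$, up to the blow-up time of the limit equation. The limit is the Keller–Segel model with the microscopic coefficients only when $\theta=0$. Otherwise the mobility of the cells is multiplied by an explicit factor $\kappa<1$, and their diffusivity by $\kappa^2$. Every subcritical population thus becomes supercritical when $\theta$ is large enough. For cells of fixed size and small sensitivity, we deduce that the mean-field description is valid at times $e^{o(N)}$ and breaks down at times exponential in $N$.

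**Classification:** 60K35, 60H10, 60H07, 92C17.

## 1 Introduction

In the plane, the parabolic-parabolic Keller–Segel model for a cell density $\rho$ and a chemical concentration $c$ is

$$\partial_t\rho=\tfrac12\Delta\rho-\chi\nabla\cdot(\rho\nabla c),\qquad \alpha\,\partial_tc=\tfrac12\Delta c-\lambda c+\rho. \tag{1.1}$$

Here $\alpha,\chi>0$, $\lambda\ge0$, and $\rho_0$ is a probability density. The critical sensitivity is $\chi=2\pi$. See Calvez and Corrias [3] for global existence below this value and Mizoguchi [14] for blow-up above it.

Talay and Tomašević [17] proposed to solve the second equation and to read the first one as a McKean–Vlasov equation with memory. Let $g_t$ be the density of Brownian motion at time $t$, and let $k_u:=\alpha^{-1}g_{u/\alpha}$. For $\varepsilon\ge0$ and a flow of measures $(\mu_s)$, set

$$K^\varepsilon_u:=\chi e^{-\lambda u/\alpha}\nabla k_{u+\varepsilon},\qquad B^\varepsilon[\mu](t,x):=\chi e^{-\lambda t/\alpha}(g_{t/\alpha}*\nabla c_0)(x)+\int_0^t(K^\varepsilon_{t-s}*\mu_s)(x)\,ds,$$

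and write $B:=B^0$. Then $\chi\nabla c=B[\rho]$, and the non-linear process of [17] solves $dX_t=dW_t+B[\rho](t,X_t)dt$ with $X_t\sim\rho_t$. The corresponding particle system is

$$dX^i_t=dW^i_t+B^\varepsilon[\mu^N](t,X^i_t)\,dt,\qquad \mu^N_t:=\frac1N\sum_{j=1}^N\delta_{X^j_t}. \tag{1.2}$$

In (1.2) each cell releases the chemical with the profile $g_{\varepsilon/\alpha}$, and all the cells follow the same field. In particular, a cell senses its own secretion.

Without cut-off, the term $j=i$ is removed from the drift. Jabir, Talay and Tomašević [12] proved propagation of chaos for that system on the line. In the plane, Fournier and Tomašević [8] constructed it for small $\chi$ and showed that the limit points of its empirical measure solve (1.1). They treat a two-species version, again for small $\chi$, in [9]. The planar non-linear process is studied in [18], and we refer to [1, 7] for the parabolic-elliptic model.

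Regularized systems with memory are considered in [5], and in [20] with an algebraic cut-off. For a fixed regularization and a convex confining potential, Budhiraja and Fan [2] and Le Meur [13] obtain estimates which are uniform in time. All these works recover the equation that one expects. On the other hand, physicists have predicted that a cell is slowed down by its own trail [10, 15, 19].

Our objective is to determine when this effect survives in the mean-field limit, and what the limit then is. Each dyadic time scale between $\varepsilon$ and $1$ exerts on a cell a friction of order $\chi/N$. The relevant parameter is therefore $N^{-1}\log(1/\varepsilon)$. We identify the limit for every finite value of this parameter and every $\chi$. To our knowledge, the renormalized limit has not been obtained before.

The self-interaction is far from being a small drift, since it can be exponentially large in $N$. We write the displacement of a cell as a stochastic integral, whose integrand solves a backward Volterra equation with a random kernel. Estimating this kernel in absolute value only works for small $\chi\theta$. We show instead that it is close, as a bilinear form, to a positive combination of orthogonal projections. This positivity propagates from one scale to the next.

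Effective coefficients governed by an ordinary differential equation in the logarithm of the scale are familiar from weak coupling limits in dimension two. The closest example is the self-repelling polymer of Cannizzaro and Giles [4]. Their analysis uses a Gaussian invariant measure, which we do not have. The idea of controlling the memory term through the simultaneous distance between two cells comes from [8]. The Itô computation used there cannot absorb the self-interaction, and we replace it by a recursion over scales.

Section 2 contains the statements. Section 3 deals with a single cell. Section 4 gives a uniqueness result for the limit equation, and Section 5 bounds the interaction between distinct cells. The main theorem is proved in Section 6 and applied to large times in Section 7. The appendix contains the proof of the averaging lemma.

**Notation.** A number $\Theta\ge1$ will bound $\chi N^{-1}\log(1+T/\varepsilon)$. Constants $C$ depend only on $\alpha$ and $\Theta$. Constants $C'$ may also depend on the other fixed data, but never on $N$ or $\varepsilon$. We write $\mathbb E_t$ and $\mathbb P_t$ for conditioning on $\mathcal F_t$, and $\mathbf d$ for the bounded Lipschitz distance. We often use the bound

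$$|\partial_u^n\nabla^jk_u(x)|\le C(u+|x|^2)^{-1-n-j/2}. \tag{1.3}$$

## 2 Main results

For $\ell\ge0$, let $\kappa(\ell)\in(0,1]$ be the unique solution of

$$\frac1\kappa-1+2\alpha(1-\kappa)+\frac{\alpha^2}{3}(1-\kappa^3)=\frac{\alpha\ell}{2\pi}. \tag{2.1}$$

Equivalently, $z=1/\kappa$ solves

$$z'(\ell)=\frac{\alpha}{2\pi}\big(1+\alpha z(\ell)^{-2}\big)^{-2},\qquad z(0)=1. \tag{2.2}$$

The function $\kappa$ decreases from $1$ to $0$. Given $\kappa\in(0,1]$, the *renormalized Keller–Segel system* is

$$\partial_t\rho=\tfrac{\kappa^2}2\Delta\rho-\kappa\chi\nabla\cdot(\rho\nabla c),\qquad\alpha\,\partial_tc=\tfrac12\Delta c-\lambda c+\rho. \tag{2.3}$$

Its mild form is

$$\rho_t=g_{\kappa^2t}*\rho_0-\kappa\int_0^t\nabla g_{\kappa^2(t-s)}*\big(B[\rho](s,\cdot)\rho_s\big)\,ds. \tag{2.4}$$

Let $\rho_0$ be a bounded probability density and let $c_0\in C^1_b(\mathbb R^2)$. Since $\|K^0_u\|_{L^1}\le C\chi u^{-1/2}$, the usual contraction argument in $L^1\cap L^\infty$ gives a unique maximal solution of (2.4). It is defined on an interval $[0,T^*)$, and $\|\rho_t\|_\infty$ is unbounded if $T^*<\infty$.

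For $t\le T<T^*$ the field $B[\rho]$ is bounded. By (1.3) it has the modulus of continuity $C't^{-1/2}r\log(e+1/r)$ in space. Hence

$$d\bar X_t=\kappa\,dW_t+\kappa B[\rho](t,\bar X_t)\,dt,\qquad\bar X_0\sim\rho_0, \tag{2.5}$$

has a unique strong solution. Its marginals solve the same linear mild equation as $\rho$, so $\bar X_t\sim\rho_t$. For $\varepsilon>0$, the system (1.2) also has a unique strong solution.

**Theorem 2.1.** *Let $\alpha,\chi>0$, $\lambda\ge0$ and $c_0\in C^1_b(\mathbb R^2)$. Let the $X^i_0$ be independent with bounded density $\rho_0$, and independent of the Brownian motions. Suppose that $\varepsilon=\varepsilon_N>0$ satisfies*

$$\varepsilon_N\to0,\qquad\frac1N\log\frac1{\varepsilon_N}\to\theta\in[0,\infty).$$

*Let $\rho$ solve (2.4) with $\kappa=\kappa(\chi\theta)$, and let $\bar X^i$ solve (2.5) with the data $(X^i_0,W^i)$. Then, for every $T<T^*$ and every $i$,*

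$$\sup_{t\le T}\mathbf d(\mu^N_t,\rho_t)\to0\qquad\text{and}\qquad\sup_{t\le T}|X^i_t-\bar X^i_t|\to0\qquad\text{in probability}.$$

The limit trajectories have quadratic variation $\kappa^2t$ in each coordinate. They are therefore those of the non-linear process of [17] if and only if $\theta=0$.

**Remark 2.2.** The time change $t\mapsto t/\kappa^2$ turns (2.3) into (1.1) with sensitivity $\chi/\kappa$ and relaxation time $\alpha\kappa^2$. The critical sensitivity is thus lowered from $2\pi$ to $2\pi\kappa$. For any $\chi<2\pi$, the limit equation is supercritical when $\theta>\theta_c$, where $\theta_c$ is given by (2.1) with $\kappa=\chi/2\pi$ and $\ell=\chi\theta_c$.

Our second result concerns cells of fixed size. When $\lambda=0$, $c_0=0$ and $\chi$ is small, (2.4) has a self-similar solution $t^{-1}P_\kappa(x/\sqrt t)$ issued from $\delta_0$. Its construction is recalled in Section 7. We denote by $\mathbf d_K$ the uniform distance between distribution functions on $\mathbb R^2$.

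**Theorem 2.3.** *Let $\lambda=0$, $c_0=0$, and fix $\varepsilon>0$. Let the $X_0^i$ be independent with any fixed law, and independent of the Brownian motions. For every $\ell_0>0$ there is $\chi_0(\alpha,\ell_0)>0$ such that the following holds for $0<\chi\le\chi_0$. If $t_N\to\infty$ and $\chi N^{-1}\log t_N\to\ell\in[0,\ell_0]$, then*

$$\frac1N\sum_{i=1}^N\delta_{X^i_{t_N}/\sqrt{t_N}}\longrightarrow P_{\kappa(\ell)}\qquad\text{in probability}.$$

*Moreover, there is no deterministic flow $(\mu_t)$ such that $\sup_{t\ge0}\mathbb E\,\mathbf d_K(\mu^N_t,\mu_t)\to0$.*

We do not treat $\theta=\infty$ or times beyond $T^*$, and we give no rate of convergence in Theorem 2.1.

## 3 Preliminary: A single cell following its own trail

Let $\beta,\varepsilon>0$. For a continuous path $w$ with $w_0=0$, denote by $\Phi(w)$ the unique solution $x$ of

$$x_t=w_t+\beta\int_0^t\int_0^s\nabla k_{\varepsilon+s-r}(x_s-x_r)\,dr\,ds.$$

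On bounded time intervals, $\Phi$ is Lipschitz and continuously differentiable for the uniform norm. It commutes with orthogonal transformations of $\mathbb R^2$.

**Theorem 3.1.** *There is $\beta_0(\alpha,\Theta)>0$ with the following property. Suppose that $\beta\le\beta_0$ and $\beta\log(1+T/\varepsilon)\le\Theta$. Let $W$ be an $(\mathcal F_t)$-Brownian motion, let $b$ be bounded and progressive, and set*

$$X:=X_0+\Phi\Big(W+\int_0^\cdot b_s\,ds\Big),\qquad\kappa_h:=\kappa\big(\beta\log(1+h/\varepsilon)\big).$$

*Let $0\le t<t+h\le T$.*

*(i) There is a progressive matrix process $A$, depending on $t$ and $h$, such that $|A|\le C$ and*

$$\Big|X_{t+h}-X_t-\int_t^{t+h}A_s\,(dW_s+b_s\,ds)\Big|\le C\beta\sqrt h.$$

*(ii) One has*

$$\mathbb E_t\big|X_{t+h}-X_t-\kappa_h(W_{t+h}-W_t)\big|\le C\beta^{1/8}\sqrt h+C\,\mathbb E_t\int_t^{t+h}|b_s|\,ds.$$

The constants do not depend on the bound on $b$. By Brownian scaling we take $\varepsilon=1$ in the rest of this section, and we may assume $T\ge2$. Until Section 3.3 we also take $b=0$ and $X_0=0$, with the Brownian filtration.

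### 3.1 The linearized equation

The part of the trail laid before time $t$ acts as an external force:

$$X_{t+\cdot}-X_t=\Phi\Big(W_{t+\cdot}-W_t+\int_0^\cdot o_s\,ds\Big),\qquad o_s:=\beta\int_0^t\nabla k_{1+t+s-r}(X_{t+s}-X_r)\,dr. \tag{3.1}$$

By (1.3), $|o_s|\le C\beta(1+s)^{-1/2}$. Hence $\int_0^{T-t}|o_s|^2ds\le C\beta$. Girsanov's theorem and Pinsker's inequality give, for paths on $[0,T-t]$,

$$\big\|\mathrm{Law}(X_{t+\cdot}-X_t\mid\mathcal F_t)-\mathrm{Law}(X)\big\|_{TV}\le C\sqrt\beta. \tag{3.2}$$

For $s\le t$, consider the symmetric, $\mathcal F_t$-measurable matrix

$$H(t,s):=-\beta\int_0^s\nabla^2k_{1+t-r}(X_t-X_r)\,dr.$$

There is $C_1=C_1(\alpha)\ge1$ such that $|H(t,s)|\le C_1\beta/(1+t-s)$.

Given $[t_0,t_1]\subset[0,T]$ and a bounded progressive $\mathbb R^2$-valued process $\phi$, Picard iteration provides a unique bounded progressive solution of

$$a_s+\mathbb E_s\int_s^{t_1}H(t,s)a_t\,dt=\phi_s,\qquad t_0\le s\le t_1. \tag{3.3}$$

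Let $\Lambda(h)$ be the least constant such that $|a|\le\Lambda(h)$ whenever $t_1-t_0\le h$ and $|\phi|\le1$.

This equation gives the martingale representation of functionals of $X$. Let $F=f(X_h,W_h)$, where $f$ is $C^1$ with bounded gradient. The derivative of $X$ in the direction $\int_0^\cdot\dot\varphi$ is $\int_0^\cdot\xi$, where

$$\xi_t+\int_0^tH(t,s)\xi_s\,ds=\dot\varphi_t.$$

By duality, the Malliavin derivative of $F$ is $D_sF=\tilde a_s+\nabla_2f$, where $\tilde a_s+\int_s^hH(t,s)\tilde a_t\,dt=\nabla_1f$. Since $H(t,s)$ is $\mathcal F_t$-measurable, $a_s:=\mathbb E_s\tilde a_s$ solves (3.3) on $[0,h]$ with $\phi_s=\mathbb E_s\nabla_1f$. The Clark–Ocone formula [16] then reads

$$F=\mathbb EF+\int_0^h(a_s+\mathbb E_s\nabla_2f)\cdot dW_s,\qquad|a|\le\Lambda(h)\|\nabla_1f\|_\infty. \tag{3.4}$$

By symmetry $\mathbb EX_h=0$, so in particular $\mathbb E|X_h|^2\le2\Lambda(h)^2h$.

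We now introduce a deterministic approximation of $H$. By rotation invariance, the relation

$$\psi(u)\,\mathrm{Id}:=-(1+u)^2\,\mathbb E\,\nabla^2k_{1+u}(X_u)$$

defines a scalar function with $|\psi|\le C$. Set

$$m(du):=\frac{\beta u\,du}{(1+u)^2},\qquad\gamma(h):=\int_0^h\psi(u)\,m(du).$$

Note that $m([0,T])\le\Theta$.

Equip $L^2(0,h)$ with the scalar product $\langle a,a'\rangle=\frac1h\int_0^ha\cdot a'$ and its norm $\|\cdot\|$. For $0<u\le h$, let $\Pi_u$ be the orthogonal projection which averages over the cells of the dyadic partition of $[0,h]$ with mesh in $(u/2,u]$. Define

$$\Gamma_h:=\int_0^{h/2}\psi(u)\,\Pi_u\,m(du).$$

This operator multiplies constants by $\gamma(h/2)$. It is non-negative if $\psi\ge0$ on $[0,h/2]$. Finally, set $\Lambda_*:=1+16C_1\Theta e^{16C_1\Theta}$.

**Lemma 3.2 (Averaging).** *Let $t+h\le T$ and assume that $\mathbb E|X_u|^2\le2\Lambda_*^2u$ for $u\le h/2$. Then*

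$$\mathbb E_t\sup_{|a|,|a'|\le1}\Big|\frac1h\int_0^h\!\!\int_0^{s'}a'_{s'}\cdot H(t+s',t+s)\,a_s\,ds\,ds'-\langle a',\Gamma_ha\rangle\Big|\le C\beta^{1/4}.$$

*The supremum runs over measurable functions from $[0,h]$ to $\mathbb R^2$.*

The proof is in the appendix. Since the supremum is inside the expectation, the lemma applies to random $a$ and $a'$.

### 3.2 Induction over the scales

**Proposition 3.3.** *If $\beta$ is small enough, then $\Lambda(T)\le\Lambda_*$, and for all $h\le T$,*

$$\big(\mathbb E|X_h-\kappa_hW_h|^2\big)^{1/2}\le C\beta^{1/8}\sqrt h.$$

*Proof.* We prove by doubling $h_0$ that

$$\Lambda(h_0)\le\Lambda_*\qquad\text{and}\qquad\psi\ge0\ \text{ on }[0,h_0]. \tag{3.5}$$

The smallness conditions imposed on $\beta$ will not depend on $h_0$.

A Gaussian computation gives, for $\sigma\in[0,1]$,

$$-(1+h)^2\,\mathbb E\,\nabla^2k_{1+h}(\sigma W_h)=\frac{\alpha}{2\pi}\Big(1+\frac{\alpha\sigma^2h}{1+h}\Big)^{-2}\mathrm{Id}. \tag{3.6}$$

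The scalar on the right is at least $\alpha/(2\pi(1+\alpha)^2)$. Moreover, $(1+h)^2\nabla^2k_{1+h}$ is Lipschitz with constant $C(1+h)^{-1/2}$. As $|X_h-W_h|\le C\beta h$, we get $\psi\ge0$ on $[0,1]$. Also $\Lambda(1)\le2$ when $C_1\beta\le1/2$. So (3.5) holds for $h_0=1$.

Assume (3.5), and consider lengths $h\le2h_0\wedge T$. For these, Lemma 3.2 applies and $\Gamma_h\ge0$.

*Step 1: a crude bound.* Consider (3.3) with $|\phi|\le1$ and $h_0<t_1-t_0\le2h_0$. On $[t_1-h_0,t_1]$ we have $|a|\le\Lambda_*$. On $[t_0,t_1-h_0]$, the process $a$ solves an equation of the same form, with a source bounded by $1+C_1\Theta\Lambda_*$. Therefore $\Lambda(2h_0)\le\Lambda_*(1+C_1\Theta\Lambda_*)\le C$.

*Step 2: recovering the constant $\Lambda_*$.* Let $a$ solve (3.3) with $|\phi|\le1$ and $t_1-t_0\le2h_0$. Extend $a$ by zero after $t_1$, and fix $t\in[t_0,t_1)$. Let $J$ be the least integer with $2^J\ge T$, so that $\beta(J+1)\le4\Theta$. For $0\le j\le J$, put

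$$n_j:=\Big(2^{-j}\,\mathbb E_t\int_t^{t+2^j}|a_s|^2ds\Big)^{1/2}.$$

Multiply (3.3) by $a_s$, integrate over $I:=[t,(t+2^j)\wedge t_1]$ and apply $\mathbb E_t$. This gives

$$2^jn_j^2\le2^jn_j-\mathbb E_t\int_I\int_s^{t_1}a_{s'}\cdot H(s',s)\,a_s\,ds'\,ds.$$

We split the double integral according to the position of $s'$.

- The part with $s'\in I$ has conditional expectation at least $-C\beta^{1/4}2^j$. This follows from Lemma 3.2, Step 1 and the non-negativity of $\Gamma_{|I|}$.
- The part with $s'\in[t+2^j,t+2^{j+1}]$ is at most $C\beta2^j$ in absolute value, by Step 1.
- For $s'\in[t+2^{i-1},t+2^i]$ with $i\ge j+2$, we have $|H(s',s)|\le4C_1\beta2^{-i}$. By the Cauchy–Schwarz inequality, this part contributes at most $4C_1\beta\,2^jn_jn_i$.

Consequently,

$$n_j^2\le n_j\Big(1+4C_1\beta\sum_{i>j}n_i\Big)+C\beta^{1/4}.$$

For small $\beta$ this implies $n_j\le2+4C_1\beta\sum_{i>j}n_i$. A downward induction gives $n_j\le2e^{16C_1\Theta}$ for all $j$. Equation (3.3) at time $t$ now yields

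$$|a_t|\le1+2C_1\beta\sum_{j=0}^Jn_j\le\Lambda_*.$$

Hence $\Lambda(2h_0)\le\Lambda_*$.

*Step 3: Gaussian approximation.* Let $h\le2h_0\wedge T$ and $\hat\kappa_h:=(1+\gamma(h/2))^{-1}\in(0,1]$. Fix a unit vector $e$, and let $a$ solve (3.3) on $[0,h]$ with $\phi\equiv e$. By (3.4), $e\cdot X_h=\int_0^ha_s\cdot dW_s$.

Test (3.3) against the bounded adapted process $v:=a-\hat\kappa_he$. By Lemma 3.2,

$$\big|\mathbb E\langle(1+\Gamma_h)a-e,v\rangle\big|\le C\beta^{1/4}.$$

Now $(1+\Gamma_h)\hat\kappa_he=e$, so the expectation equals $\mathbb E\langle(1+\Gamma_h)v,v\rangle\ge\mathbb E\|v\|^2$. The Itô isometry gives

$$\big(\mathbb E|X_h-\hat\kappa_hW_h|^2\big)^{1/2}\le C\beta^{1/8}\sqrt h. \tag{3.7}$$

In view of (3.6),

$$\psi(h)=\frac{\alpha}{2\pi}\Big(1+\frac{\alpha\hat\kappa_h^2h}{1+h}\Big)^{-2}+O(\beta^{1/8}). \tag{3.8}$$

This is positive for small $\beta$, which completes the induction. The constants in (3.7) and (3.8) do not depend on $h_0$.

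*Step 4: the value of $\hat\kappa_h$.* Set $\hat z(\ell):=1+\gamma(h)$ for $\ell=\beta\log(1+h)$. Note that $\gamma(h)-\gamma(h/2)=O(\beta)$ and $\int_0^\infty\beta(1+u)^{-2}du=\beta$. Integrating (3.8) against $m$ therefore gives

$$\hat z(\ell)=1+\int_0^\ell\frac{\alpha}{2\pi}\big(1+\alpha\hat z(\ell')^{-2}\big)^{-2}d\ell'+O(\beta^{1/8}).$$

Gronwall's lemma and (2.2) show that $|\hat\kappa_h-\kappa_h|\le C\beta^{1/8}$. We conclude with (3.7). ∎

### 3.3 Proof of Theorem 3.1

As in (3.1), we have $X_{t+\cdot}-X_t=\Phi(\hat w)$, where

$$\hat w:=W_{t+\cdot}-W_t+\int_0^\cdot(b_{t+s}+o_s)\,ds,\qquad\int_0^h|o_s|\,ds\le C\beta\sqrt h.$$

The drift of $\hat w$ is bounded, so $\hat w$ is a Brownian motion under an equivalent probability. The almost sure identity (3.4) thus remains valid with $W$ replaced by $\hat w$. Its constant term is unchanged, and its integrand is the same bounded non-anticipative functional of the path.

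Taking for $f$ the coordinates of its first argument gives (i).

For (ii), take $f(x,y)=(\sigma^2+|x-\kappa_hy|^2)^{1/2}$, apply $\mathbb E_t$ and let $\sigma\to0$. By Proposition 3.3,

$$\mathbb E_t|\Phi(\hat w)_h-\kappa_h\hat w_h|\le C\beta^{1/8}\sqrt h+(\Lambda_*+1)\,\mathbb E_t\int_0^h|b_{t+s}+o_s|\,ds.$$

It remains to replace $\hat w_h$ by $W_{t+h}-W_t$, which costs an error of the same form. ∎

## 4 The renormalized McKean–Vlasov–Fokker–Planck equation

We return to the original variables. For a flow of measures of mass at most one, and $t\le T$, define

$$I^\varepsilon_q[\mu](t,x):=\int_0^t\int\big(\varepsilon+t-s+|x-y|^2\big)^{-1-q/2}\mu_s(dy)\,ds.$$

By (1.3), $|B^\varepsilon[\mu]|\le C'+C\chi I^\varepsilon_1[\mu]$.

Let $0\le\varepsilon\le\eta$ and write $\varrho^2:=\varepsilon+u+|x|^2$. Again by (1.3),

$$|K^\varepsilon_u(x)-K^\eta_u(x)|\le C\chi\min(\varrho^{-3},\eta\varrho^{-5})\le C\chi\eta^{1/4}\varrho^{-7/2}.$$

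It follows that

$$|B^\varepsilon[\mu]-B^\eta[\mu]|\le C\chi\,\eta^{1/4}I^\varepsilon_{3/2}[\mu]. \tag{4.1}$$

We say that a measure is $(\delta,r_0)$-*spread* if it gives mass at most $\delta$ to every closed ball of radius $r_0$.

**Lemma 4.1.** *Suppose that $\mu_s$ is $(\delta,r_0)$-spread for all $s<t$. Then, at time $t$,*

$$I^\varepsilon_1[\mu]^{3/2}\le C'+C\sqrt\delta\,I^\varepsilon_{3/2}[\mu],\qquad\big\|(I^0_1[\mu]-C')_+\big\|_{L^{2,\infty}(\mathbb R^2)}\le C\sqrt\delta.$$

*Proof.* Let $\varrho^2:=\varepsilon+t-s+|x-y|^2$ and $R>0$. A dyadic shell $\{r/2\le\varrho\le r\}$ with $r\le r_0$ contributes at most $8\delta/r$ to $I^\varepsilon_1$. So the region $\{\varrho\ge R\}$ contributes at most $C\delta/R+Tr_0^{-3}$.

The contribution of $\{\varrho<R\}$ is at most $R^{1/2}I^\varepsilon_{3/2}$. Optimizing over $R$ proves the first inequality.

The same contribution has norm at most $CR$ in $L^1(dx)$. Hence the set $\{I^0_1-Tr_0^{-3}>2C\delta/R\}$ has measure at most $CR^2/\delta$, for every $R$. This is the second inequality. ∎

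Let $\kappa\in[\kappa(\Theta),1]$, let $\rho$ be the bounded solution of (2.4), and let $\tau\le T<T^*$.

**Proposition 4.2.** *There is $\delta_0(\alpha,\Theta)>0$ with the following property. Let $(\mu_t)_{t\le\tau}$ be a weakly continuous flow of probability measures with $\mu_0=\rho_0$. Assume that:*

1. *$\mu_t$ is $(\delta,r_0)$-spread for $t<\tau$, where $\chi^2\delta\le\delta_0$;*
2. *$\int_0^\tau\int I^0_{3/2}[\mu]\,d\mu_t\,dt<\infty$;*
3. *$\partial_t\mu=\frac{\kappa^2}{2}\Delta\mu-\kappa\nabla\cdot(B[\mu]\mu)$ in the sense of distributions.*

*Then $\mu_t=\rho_t$ for all $t\le\tau$.*

*Proof.* By Lemma 4.1, $\int_0^\tau\int|B[\mu]|^{3/2}d\mu_t\,dt<\infty$. The total variation of the flux $B[\mu]\mu_t$ therefore belongs to $L^{3/2}(0,\tau)$, and $\mu$ satisfies (2.4). As $\|\nabla g_t\|_{L^{3/2}}=Ct^{-5/6}$, Young's inequality shows that $\mu$ has a density in $L^{3/2}((0,\tau)\times\mathbb R^2)$.

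Write $|B[\mu]|\mu=\mu^{1/3}\cdot\mu^{2/3}|B[\mu]|$. By Hölder's inequality the flux belongs to $L^p((0,\tau)\times\mathbb R^2)$, with $p:=9/8$. Set

$$\nu:=\mu-\rho,\qquad j:=B[\mu]\mu-B[\rho]\rho,\qquad y(t):=\|j\|_{L^p((0,t)\times\mathbb R^2)}<\infty.$$

Then $\nu_t=-\kappa\int_0^t\nabla g_{\kappa^2(t-s)}*j_s\,ds$. Maximal $L^p$ regularity for the heat equation and Young's inequality give

$$\|\nabla\nu\|_{L^p((0,t)\times\mathbb R^2)}\le Cy(t),\qquad\|\nu_t\|_{L^p}\le C\int_0^t(t-s)^{-1/2}\|j_s\|_{L^p}\,ds.$$

We decompose $j=\nu B[\mu]+\rho\,(B[\mu]-B[\rho])$.

Hölder's inequality in Lorentz spaces and the embedding $W^{1,p}\subset L^{2p/(2-p),\,p}$ (see [11]) give $\|fV\|_{L^p}\le C\|V\|_{L^{2,\infty}}\|\nabla f\|_{L^p}$. By Lemma 4.1, the first term of $j$ thus has norm at most $(C\chi\sqrt\delta+C'\sqrt t)\,y(t)$ on $(0,t)\times\mathbb R^2$.

For the second term we use $\|K^0_u\|_{L^1}\le C\chi u^{-1/2}$ and the bound on $\nu$:

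$$\big\|\rho_s\,(B[\mu]-B[\rho])(s,\cdot)\big\|_{L^p}\le C\chi\|\rho_s\|_\infty\int_0^s\|j_{s'}\|_{L^p}\,ds'. \tag{4.2}$$

Altogether $y(t)\le(C\chi\sqrt\delta+C'\sqrt t)\,y(t)$. If $\delta_0$ is small, $j$ vanishes on a time interval of fixed length. The argument can then be repeated from the end of that interval. ∎

## 5 A bound on the interaction before concentration

We work in the setting of Theorem 2.1, with $\beta:=\chi/N$ and $\Theta:=1+\chi\theta$. Theorem 3.1 applies for all large $N$. Of the initial condition, this section only uses exchangeability.

Fix $\delta,r_0>0$ and a Lipschitz function $\varphi$ with $\mathbf 1_{\{|x|\le1\}}\le\varphi\le\mathbf 1_{\{|x|\le2\}}$. Set

$$\mathcal C(\mu):=\sup_x\int\varphi\Big(\frac{y-x}{r_0}\Big)\mu(dy),\qquad\tau_N:=T\wedge\inf\{t:\mathcal C(\mu^N_t)\ge\delta\}.$$

The functional $\mathcal C$ is continuous for $\mathbf d$. Let $\mu^{N,i}:=\frac1N\sum_{j\ne i}\delta_{X^j}$ and

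$$b^i_t:=\mathbf 1_{\{t<\tau_N\}}\Big(B^\varepsilon[\mu^{N,i}](t,X^i_t)+\beta\int_0^t\big(e^{-\lambda(t-s)/\alpha}-1\big)\nabla k_{\varepsilon+t-s}(X^i_t-X^i_s)\,ds\Big).$$

The second term in the parentheses is at most $C'/N$. Up to time $\tau_N$ we have

$$X^i=X^i_0+\Phi\Big(W^i+\int_0^\cdot b^i_s\,ds\Big). \tag{5.1}$$

From now on $X^i$ denotes the process defined by (5.1) on the whole of $[0,T]$. This modified system is exchangeable and agrees with (1.2) until $\tau_N$. Put

$$\mathcal B:=\mathbb E\int_0^T|b^1_t|^{3/2}dt,\qquad\mathcal L:=\mathbb E\int_0^TI^\varepsilon_{3/2}[\mu^{N,1}](t,X^1_t)\,dt.$$

Both quantities are finite because $\varepsilon>0$.

**Proposition 5.1.** *There is $\delta_1(\alpha,\Theta)>0$ such that, if $\chi^3\delta\le\delta_1$, then $\mathcal B+\mathcal L\le C'$ for all large $N$.*

*Proof.* Before $\tau_N$, the measures $\mu^{N,1}_s$ are $(\delta,r_0)$-spread. Lemma 4.1 gives

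$$\mathcal B\le C'+C(\chi^3\delta)^{1/2}\mathcal L. \tag{5.2}$$

It therefore suffices to prove that $\mathcal L\le C'+C\mathcal B$.

Below, $r$ runs over the finite set of powers of two in $[\sqrt\varepsilon,1]$. Define

$$Z:=X^1-X^2,\qquad\pi(R):=\int_0^T\mathbb P(|Z_t|\le R)\,dt,\qquad\mathcal P:=\sum_rr^{-3/2}\pi(r).$$

Let $\mathsf b:=|b^1|+|b^2|$, extended by zero after $T$, and let $\mathsf b^*_t:=\sup_{h>0}\frac1h\int_t^{t+h}\mathsf b_s\,ds$. Summing a geometric series and using the Hardy–Littlewood maximal inequality, we get for $y>0$

$$\sum_rr^{-3/2}\int_0^T\mathbb P(\mathsf b^*_t>y/r)\,dt\le Cy^{-3/2}\mathcal B. \tag{5.3}$$

Let $L\ge1$ be a power of two and let $\sigma>0$. The function $\exp(-|x|^2/(\sigma L^2r^2))$ is at most $C_\sigma\sum_{n\ge0}4^{-n}\mathbf 1_{\{|x|\le2^nLr\}}$. Shifting the summation index $r$, we obtain

$$\sum_rr^{-3/2}\int_0^T\mathbb E\exp\Big(-\frac{|Z_t|^2}{\sigma L^2r^2}\Big)dt\le C_\sigma L^{3/2}(\mathcal P+T). \tag{5.4}$$

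*Step 1: removing the delay.* A dyadic decomposition of the kernel and exchangeability give

$$\mathcal L\le C'+C\sum_rr^{-7/2}\int_0^T\int_s^{(s+r^2)\wedge T}\mathbb P\big(|X^1_t-X^2_s|\le r\big)\,dt\,ds.$$

Let $s\le t\le s+r^2$. On $\{\mathsf b^*_s\le1/r\}$, Theorem 3.1(i) shows that $X^1_t-X^1_s$ is within $Cr$ of a stochastic integral whose bracket is at most $Cr^2$. The exponential martingale inequality yields

$$\mathbb P\big(|X^1_t-X^2_s|\le r\big)\le\mathbb P(\mathsf b^*_s>1/r)+C\,\mathbb E\,e^{-|Z_s|^2/(Cr^2)}.$$

By (5.3) and (5.4), $\mathcal L\le C'+C(\mathcal B+\mathcal P)$.

*Step 2: from the scale $Lr$ to the scale $r$.* Let $h:=L^2r^2$ and $t+h\le T$. Consider the event

$$E:=\Big\{\int_t^{t+h}\mathsf b_s\,ds\le r/L^2\Big\},$$

which contains $\{\mathsf b^*_t\le L^{-4}/r\}$. We bound $p_t:=\mathbb P_t(E,\ |Z_{t+h}|\le r)$ in two ways.

First, as in Step 1, $p_t\le Ce^{-|Z_t|^2/(Ch)}$.

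Second, switch off $b^1$ and $b^2$ when $\int_t^\cdot\mathsf b$ reaches $r/L^2$. This does not change $Z_{t+h}$ on $E$. Let $\Delta$ be the increment of $W^1-W^2$ over $[t,t+h]$. Theorem 3.1(ii) and Markov's inequality give

$$\mathbb P_t\big(E,\ |Z_{t+h}-Z_t-\kappa_h\Delta|>r\big)\le C(\beta^{1/8}L+L^{-2}).$$

Since $\kappa_h\ge\kappa(\Theta)$, we also have $\mathbb P_t(|Z_t+\kappa_h\Delta|\le2r)\le CL^{-2}$. Hence $p_t\le CL^{-2}$ as soon as $\beta^{1/8}\le L^{-3}$.

A geometric mean of the two bounds gives $p_t\le CL^{-7/4}e^{-|Z_t|^2/(Ch)}$. Integrating in time,

$$\pi(r)\le L^2r^2+CL^{-7/4}\int_0^T\mathbb E\,e^{-|Z_t|^2/(CL^2r^2)}dt+\int_0^T\mathbb P(\mathsf b^*_t>L^{-4}/r)\,dt.$$

Multiply by $r^{-3/2}$ and sum over $r$. By (5.3) and (5.4),

$$\mathcal P\le CL^2+CL^{-1/4}(\mathcal P+T)+CL^6\mathcal B.$$

Choose $L=L(\alpha,\Theta)$ such that $CL^{-1/4}\le1/2$. For large $N$ we get $\mathcal P\le C'+C\mathcal B$. With Step 1 and (5.2), this proves the proposition. ∎

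## 6 Proof of Theorem 2.1: Propagation of chaos

Choose $\delta$ such that $\chi^2\delta\le\delta_0$ and $\chi^3\delta\le\delta_1$. Since $\rho$ is bounded on $[0,T]$, we can then choose $r_0$ such that $\mathcal C(\rho_t)\le\delta/2$ for all $t\le T$. We consider the modified system (5.1).

### 6.1 Tightness

Let

$$\xi(s,t):=\Big(|X^1_t-X^1_s|-C\int_s^t|b^1_u|\,du\Big)_+,$$

with $C$ as in Theorem 3.1(i). That theorem gives $\mathbb E\,\xi(s,t)^8\le C|t-s|^4$. The function $\xi$ is continuous and satisfies $\xi(s,t')\le\xi(s,t)+\xi(t,t')$, so Kolmogorov's chaining argument applies to it. Together with the bound on $\mathcal B$, this gives

$$\mathbb E\sup_{s<t\le T}\frac{|X^1_t-X^1_s|}{|t-s|^{1/4}}\le C'. \tag{6.1}$$

By exchangeability, $(\mu^N,\tau_N)$ is tight in $C([0,T];\mathcal M_1(\mathbb R^2))\times[0,T]$, where $\mathcal M_1$ denotes the probability measures.

### 6.2 The effective mobility

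Set $Y^i_t:=X^i_0+\kappa W^i_t+\kappa\int_0^tb^i_s\,ds$. We claim that

$$\mathbb E\sup_{t\le T}|X^i_t-Y^i_t|\to0. \tag{6.2}$$

We drop the index $i$. Split $[0,T]$ into intervals $I$ of a fixed length $h$, and note that $\kappa_h\to\kappa$ as $N\to\infty$. Let $A$ be obtained by concatenating the processes that Theorem 3.1(i) provides on these intervals. Put $M_I:=\int_I(A_s-\kappa\,\mathrm{Id})\,dW_s$.

Comparing (i) and (ii) in Theorem 3.1, we find

$$\mathbb E|M_I|\le C\,\mathbb E\int_I|b_s|\,ds+o(1).$$

Hence $\limsup_N\sum_I\mathbb E|M_I|\le C'$. Since $A$ is bounded, $\mathbb E|M_I|^4\le Ch^2$, and so

$$\mathbb E|M_I|^2\le(\mathbb E|M_I|)^{2/3}(\mathbb E|M_I|^4)^{1/3}\le Ch^{2/3}(\mathbb E|M_I|)^{2/3}.$$

Summing over the $T/h$ intervals with Hölder's inequality,

$$\limsup_N\ \mathbb E\int_0^T|A_s-\kappa\,\mathrm{Id}|^2ds\le C'h^{1/3}.$$

At the grid points, $X-Y$ equals $\int_0^\cdot(A_s-\kappa\,\mathrm{Id})(dW_s+b_s\,ds)$ up to an error $C'\beta/\sqrt h$. We bound the martingale part by Doob's inequality. We bound the drift part by Hölder's inequality with exponents $3$ and $3/2$.

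Between grid points we use (6.1) and the same bound for $Y$. For $h\le1$, the upper limit of the left side of (6.2) is therefore at most $C'h^{1/9}$. Letting $h\to0$ proves the claim.

### 6.3 Identification of the limit

For fixed $\eta>0$, the kernel $K^\eta$ is bounded and Lipschitz. By (4.1) and Proposition 5.1,

$$\limsup_N\ \mathbb E\int_0^{\tau_N}\big|b^i_t-B^\eta[\mu^N](t,X^i_t)\big|\,dt\le C'\eta^{1/4}. \tag{6.3}$$

Let $(\mu,\tau)$ be a limit point in law of $(\mu^N,\tau_N)$. Then $\mu_0=\rho_0$. For $\varepsilon\le\eta$ we have

$$I^\eta_{3/2}[\mu^N]\le I^\varepsilon_{3/2}[\mu^{N,i}]+T\eta^{-7/4}/N.$$

Letting $N\to\infty$ and then $\eta\to0$, we deduce from the bound on $\mathcal L$ that

$$\mathbb E\int_0^T\int I^0_{3/2}[\mu]\,d\mu_t\,dt\le C'. \tag{6.4}$$

For $f\in C_c^\infty(\mathbb R^2)$ and $t\le T$, define

$$\mathcal E^\eta(\mu,\tau):=\int f\,d(\mu_t-\mu_0)-\frac{\kappa^2}2\int_0^t\!\!\int\Delta f\,d\mu_s\,ds-\kappa\int_0^{t\wedge\tau}\!\!\int B^\eta[\mu]\cdot\nabla f\,d\mu_s\,ds.$$

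This functional is bounded and continuous when $\eta>0$.

Apply Itô's formula to $\frac1N\sum_if(Y^i_t)$. The martingale part has variance $O(1/N)$. By (6.2) and the bound on $\mathcal B$, we may replace $Y^i$ by $X^i$ in the other terms at a cost $o(1)$ in $L^1$. Then (6.3) gives $\mathbb E|\mathcal E^\eta(\mu,\tau)|\le C'\eta^{1/4}$.

By (4.1) and (6.4) we can let $\eta\to0$, and we obtain $\mathcal E^0(\mu,\tau)=0$ almost surely. Using countably many $f$ and $t$, we see that $\mu$ almost surely satisfies assumptions 2 and 3 of Proposition 4.2.

By continuity of $\mathcal C$, we have $\mathcal C(\mu_t)\le\delta$ for $t<\tau$, and $\mathcal C(\mu_\tau)\ge\delta$ on $\{\tau<T\}$. The first property is assumption 1, so $\mu=\rho$ on $[0,\tau]$. The second one and the choice of $r_0$ then force $\tau=T$.

Consequently $\sup_{t\le T}\mathbf d(\mu^N_t,\rho_t)\to0$ in probability. Moreover,

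$$\mathbb P(\tau_N<T)\le\mathbb P\Big(\sup_{t\le T}\mathcal C(\mu^N_t)\ge\delta\Big)\to0.$$

The modified system thus coincides with (1.2) with probability tending to one. This proves the first assertion of the theorem.

### 6.4 Convergence of the trajectories

For fixed $\eta$, $B^\eta[\mu^N]\to B^\eta[\rho]$ uniformly, in probability. Since $\rho$ is bounded, so is $I^0_{3/2}[\rho]$. Then (4.1) shows that $B^\eta[\rho]\to B[\rho]$ uniformly as $\eta\to0$. With (6.2) and (6.3) we get

$$X^i_t=X^i_0+\kappa W^i_t+\kappa\int_0^tB[\rho](s,X^i_s)\,ds+R^N_t,$$

where $\sup_{t\le T}|R^N_t|\to0$ in probability. Subtract (2.5) and apply Osgood's lemma, with the modulus of continuity of $B[\rho]$ given in Section 2. This proves the second assertion. ∎

## 7 Application to large times: Proof of Theorem 2.3

Let $\lambda=0$, $c_0=0$, $\Theta:=1+\ell_0$ and $\kappa\in[\kappa(\Theta),1]$.

We first construct $P_\kappa$. Put $\|\rho\|_*:=\sup_{t>0}(\|\rho_t\|_{L^1}+t\|\rho_t\|_\infty)$. Splitting the time integral at $t/2$ gives

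$$\|B[\rho](t,\cdot)\|_\infty\le C\chi t^{-1/2}\|\rho\|_*.$$

The same splitting shows that the bilinear term in (2.4) has norm at most $C\chi$ for $\|\cdot\|_*$. For small $\chi$, the contraction principle gives a solution $\rho$ with $\rho_0=\delta_0$. It is unique in a fixed ball, hence self-similar. Its profile $P_\kappa:=\rho_1$ satisfies

$$\|P_\kappa-g_{\kappa^2}\|_{L^1}\le C\chi. \tag{7.1}$$

The processes $t_N^{-1/2}X^i_{t_Nt}$ solve (1.2) with $\varepsilon_N=\varepsilon/t_N$, and $\chi N^{-1}\log(1/\varepsilon_N)\to\ell$. Their initial empirical measure tends to $\delta_0$.

Every probability measure is $(1,1)$-spread. For small $\chi$, Proposition 5.1 therefore holds with $\delta=r_0=1$ and $\tau_N:=T:=1$, that is, without stopping.

Proposition 4.2 also remains valid for the self-similar solution. The boundedness of $\rho_0$ and $\rho$ was used at three places.

- We needed $g_{\kappa^2t}*\rho_0\in L^{3/2}((0,1)\times\mathbb R^2)$. This holds for any probability measure $\rho_0$.
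- We needed $B[\rho]\rho\in L^{9/8}((0,1)\times\mathbb R^2)$. This holds since $\|B[\rho]\rho_t\|_{L^{9/8}}\le Ct^{-11/18}$.
- In (4.2) we now have $\|\rho_s\|_\infty\le C/s$. By Hardy's inequality, this term has norm at most $C\chi y(t)$, which is absorbed for small $\chi$.

Sections 6.1–6.3 then show that the rescaled empirical measure at time $1$ converges to $P_{\kappa(\ell)}$.

For the last assertion, note that (7.1) gives $P_{\kappa(\ell_0)}\ne P_1$ when $\chi$ is small. Take $t_N:=e^{\ell_0N/\chi}$. After rescaling, $\mu^N_{t_N}$ tends to $P_{\kappa(\ell_0)}$, while $\mu^{N^2}_{t_N}$ tends to $P_1$. Both limits have densities, so the convergence holds for $\mathbf d_K$. This distance is invariant under dilations, and hence

$$\mathbb E\,\mathbf d_K\big(\mu^N_{t_N},\mu^{N^2}_{t_N}\big)\to\mathbf d_K\big(P_{\kappa(\ell_0)},P_1\big)>0.$$

By the triangle inequality, no flow can approximate both systems uniformly in time. ∎

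## 8 Appendix: Proof of Lemma 3.2

We first reduce to $t=0$. The kernel $H(t+s',t+s)$ differs by at most $C\beta/(1+s')$ from the kernel built on the path $X_{t+\cdot}-X_t$. This changes the supremum by at most $C\beta$. For $t=0$, the supremum is a functional of the path which is bounded by $C$. In view of (3.2), it suffices to treat $t=0$.

Extend $a$ by zero to negative times, and set

$$\bar a^u_s:=\frac1u\int_{s-u}^sa,\qquad G_u(s):=-\mathbf 1_{\{s\ge u\}}(1+u)^2\,\nabla^2k_{1+u}(X_s-X_{s-u}).$$

Then $|G_u|\le C$. By Fubini's theorem, the bilinear form in the lemma equals

$$\int_0^h\langle a',G_u\bar a^u\rangle\,m(du).$$

Let $L$ be a power of two in $[1/\beta,2/\beta)$. The scales $u\in[h/L,h]$ have $m$-measure at most $\beta\log L$, and we discard them both here and in $\Gamma_h$.

For $u<h/L$, put $d_u(a):=\|\Pi_{u/L}a-\Pi_{Lu}a\|$. Its square is a sum of $2\log_2L$ consecutive squared dyadic martingale differences of $a$. Each difference occurs for a set of $u$ whose $du/u$-measure is $2\log L$ at most. Since $m(du)\le\beta\,du/u$, orthogonality and the Cauchy–Schwarz inequality give

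$$\int_0^{h/L}d_u(a)\,m(du)\le C\sqrt{\beta\log L}\qquad\text{whenever }|a|\le1. \tag{8.1}$$

We now transform $\langle a',G_u\bar a^u\rangle$ in four steps.

*1. Replacing $a'$ by $\Pi_{u/L}a'$.* The function $\bar a^u$ varies by at most $2/L$ on each cell of the partition defining $\Pi_{u/L}$. The error is therefore at most $C/L+CU_u$, where

$$U_u:=\frac1h\int_0^h|G_u-\Pi_{u/L}G_u|\,ds.$$

Let $u\le s\le s'\le s+u/L$. By (1.3),

$$|G_u(s')-G_u(s)|\le C\min\Big(1,\frac{|X_{s'}-X_s|}{\sqrt u}\Big)+C\min\Big(1,\frac{|X_{s'-u}-X_{s-u}|}{\sqrt u}\Big).$$

By (3.2) and the assumption of the lemma, the right side has expectation at most $C(L^{-1/2}+\sqrt\beta)$. The cells that meet $[0,u]$ cover a fraction at most $2/L$ of $[0,h]$. Hence $\mathbb EU_u\le C\sqrt\beta$.

*2. Passing to the coarse partition.* Replacing $\Pi_{u/L}a'$ by $\Pi_{Lu}a'$ costs $Cd_u(a')$.

Next, the moving averages over windows of length $u$ of $a$ and of $\Pi_{u/L}a$ differ by at most $4/L$. Those of $\Pi_{u/L}a$ and of $\Pi_{Lu}a$ differ by at most $d_u(a)$ in norm. The moving average of $\Pi_{Lu}a$ equals $\Pi_{Lu}a$ outside a fraction $2/L$ of $[0,h]$. So $\bar a^u$ may be replaced by $\Pi_{Lu}a$ at a cost $C/L+Cd_u(a)$. We are left with

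$$\langle\Pi_{Lu}a',G_u\Pi_{Lu}a\rangle=\langle\Pi_{Lu}a',(\Pi_{Lu}G_u)\Pi_{Lu}a\rangle.$$

*3. Averaging in time.* If $s'\ge s+u$, then $G_u(s)$ is $\mathcal F_{s'-u}$-measurable. By (3.2),

$$\big|\mathbb E_{s'-u}G_u(s')-\psi(u)\mathrm{Id}\big|\le C\sqrt\beta.$$

Expanding the square on each cell of the partition defining $\Pi_{Lu}$, we find that $V_u:=\|\Pi_{Lu}G_u-\psi(u)\mathrm{Id}\|$ satisfies $\mathbb EV_u^2\le C(L^{-1}+\sqrt\beta)$. Replacing $\Pi_{Lu}G_u$ by $\psi(u)\mathrm{Id}$ costs $CV_u$.

*4. Returning to $\Pi_u$.* Replacing $\Pi_{Lu}$ by $\Pi_u$ in both factors costs $C(d_u(a)+d_u(a'))$.

Altogether,

$$\big|\langle a',G_u\bar a^u\rangle-\psi(u)\langle a',\Pi_ua\rangle\big|\le C\big(L^{-1}+U_u+V_u+d_u(a)+d_u(a')\big).$$

The variables $U_u$ and $V_u$ do not depend on $a$ or $a'$. Integrate against $m$, use (8.1), and take the supremum and then the expectation. The result is at most

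$$C\big(\beta\log L+L^{-1}+\sqrt\beta+\beta^{1/4}+\sqrt{\beta\log L}\big)\le C\beta^{1/4}.\qquad∎$$
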